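\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
{\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}}

\title[Common Fourier coefficients and quadratic twists]{Common Fourier coefficients of modular forms of half integral weight and simultaneous non-vanishing of quadratic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks
\begin{document}
\maketitle

Let $f,g$ be modular forms on $\Gamma_{0}(N)$ with Fourier coefficients $a_{n}(f),a_{n}(g)$. The series
\begin{align*}
L(s;f,g)=\sum_{n=1}^{\infty}a_{n}(f)\overline{a_{n}(g)}\,n^{-s}
\end{align*}
has a meromorphic continuation and a functional equation, by the Rankin-Selberg method as extended by Zagier \cite{Zagier} and Tsuyumine \cite{Tsuyumine}. If $f,g$ are orthogonal eigenforms of half integral weight, then the method does not even tell whether the series is $0$. By the theorem of Waldspurger \cite{W1}, the question is whether two newforms have a common quadratic twist at which both central $L$-values are nonzero. It is raised in this form by Hoffstein and Kontorovich \cite[\S1.4]{HK}. The same question can be asked for any number of forms, and then no Rankin-Selberg integral is known.

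We answer it for any number of forms under a parity condition. Let $F_{1},\dots,F_{r}$ be newforms of weights $2k_{1},\dots,2k_{r}$, of arbitrary levels and with trivial characters. Let $\mathfrak{l}_{i}$ be a prime above $2$ of the field of coefficients of $F_{i}$. The condition is that
\begin{align}
a_{p_{0}}(F_{i})\not\equiv0\pmod{\mathfrak{l}_{i}}\qquad(1\le i\le r)\label{cond:odd}
\end{align}
for one odd prime $p_{0}$ not dividing the levels. We prove that \emph{under (\ref{cond:odd}) the root numbers are the only obstruction}. Namely, if some quadratic twist gives all the $F_{i}$ the root number $+1$, then
\begin{align}
L(k_{1},F_{1}\otimes\chi_{d})\cdots L(k_{r},F_{r}\otimes\chi_{d})\ne0\label{eqn:goal}
\end{align}
for $\gg X/\log X$ square free integers $d$ with $|d|\le X$ (Corollary \ref{cor:main}). The prime factors of $d$ can be largely prescribed (Theorem \ref{thm:twists}). The condition (\ref{cond:odd}) holds for any number of forms whose Galois representations modulo $2$ are not solvable. It also holds for any three forms, and for any number of mutually congruent forms, whose semisimple representations modulo $2$ are nontrivial (Lemma \ref{lem:odd}). We do not treat the families for which it fails (Remark \ref{rem:limit}).

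The product in (\ref{eqn:goal}) is the central value of an $L$-function of degree $2r$, and the method of moments stops at $r=2$. Li \cite{Li} evaluates the moment for $F_{1}=F_{2}$, while for $F_{1}\ne F_{2}$ Wei and Zhai \cite{WZ} obtain an upper bound. Pairs of forms or of elliptic curves are studied also by Coogan and Jim\'enez-Urroz \cite{CJ} and by Munshi \cite{Munshi}. The closest result to ours is that of Kriz and Nordentoft \cite{KN}. Under the same condition (\ref{cond:odd}) they find many $d$ with (\ref{eqn:goal}), provided that one such $d$ is given, and it is this proviso that we remove. For elliptic curves over $\mathbf{Q}$, simultaneous non-vanishing follows from Goldfeld's density conjecture, for which we refer to the recent preprints of Smith \cite{Smith2}, OpenAI \cite{OpenAI}, and Burungale and Tian \cite{BT}. We use none of these results, and neither Selmer groups nor Euler systems occur in the proof of (\ref{eqn:goal}).

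Our starting point is the observation of Ono and Skinner \cite{OS} (see also Ono \cite{Ono}) that a form $f$ of half integral weight is congruent modulo $2$ to one of integral weight. Hence the first $2$-adic digit of $a_{p}(f)$ is a function of the Frobenius element of $p$. This digit may vanish for one or another of our forms at every $p$, and the later digits are not under control. We therefore consider the coefficients $a_{mp}(f)$ for $m$ in a large cube, together with their divided differences in $m$. These are divided congruences in the sense of Katz \cite{Katz}, and they play the role of the measures in \cite{KN}. The main step is to construct commutators in the Galois group which change the differences of high order independently and fix those of low order (Sect.~\ref{sect:comm}). For this we use the matrix calculus of pseudo-representations, as Bella\"iche \cite{Bellaiche} does for coefficients of forms of integral weight. The plan of taking differences over a cube of twists, and of counting the possible configurations of the lower digits, is borrowed from the work of Smith \cite{Smith1} on Selmer groups.

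The following notation is used throughout. We put $\mathbf{e}(z)=e^{2\pi\sqrt{-1}z}$ and $\theta(z)=\sum_{n\in\mathbf{Z}}\mathbf{e}(n^{2}z)$. The space of cusp forms of weight $k+1/2$, level $N$ and character $\chi$ in the sense of Shimura \cite{Shimura} is $\mathbf{S}_{k+1/2}(N,\chi)$. The character attached to $\mathbf{Q}(\sqrt{m})$ is $\chi_{m}$. The group $G=\mathrm{Gal}(\overline{\mathbf{Q}}/\mathbf{Q})$ carries the Haar measure of mass $1$, $\sigma_{p}\in G$ is a Frobenius element at $p$, and Dirichlet characters are regarded also as characters of $G$. We always assume that $8|N$. Let $\mathcal{C}(N)$ be the set of positive integers which are prime to $N$ and are squares modulo $N$. Let $G(N)$ be the subgroup of $G$ fixing $\sqrt{-1}$ and the square roots of the prime divisors of $N$. A prime $p\nmid N$ lies in $\mathcal{C}(N)$ if and only if $\sigma_{p}\in G(N)$.

\section{Modular forms modulo $2$}\label{sect:mod2}
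This section attaches Galois traces to the linear combinations of the series $\sum_{n}a_{mn}(f)\mathbf{e}(nz)$.

Let $k\ge1$. We call $f\in\mathbf{S}_{k+1/2}(N,\chi)$ an {\it eigenform} if for each prime $p\nmid N$ it is an eigenfunction of $T(p^{2})$, that is, if there is $\omega(p)$ with
\begin{align}
a_{p^{2}n}(f)+\chi(p)\Bigl(\tfrac{(-1)^{k}n}{p}\Bigr)p^{k-1}a_{n}(f)+\chi(p)^{2}p^{2k-1}a_{n/p^{2}}(f)=\omega(p)a_{n}(f)\label{eqn:hecke}
\end{align}
for all $n$. We identify $\mathbf{C}$ with $\overline{\mathbf{Q}}_{2}$ by an isomorphism of fields. Let $\mathfrak{o}$ be the valuation ring of $\overline{\mathbf{Q}}_{2}$, and let $\mathbf{F}=\overline{\mathbf{F}}_{2}$ be its residue field. A Fourier series $H$ is {\it integral} if its coefficients lie in $\mathfrak{o}$, and then $\widetilde{H}$ is its reduction to $\mathbf{F}$. A congruence modulo $2$ means one modulo $2\mathfrak{o}$.

We recall that the cusp forms of a given integral weight $\ge2$ on $\Gamma_{1}(M)$ have a basis with coefficients in $\mathbf{Z}$, and that the Hecke operators $T_{p}$ and the diamond operators $\langle p\rangle$ $(p\nmid M)$ preserve integrality (\cite[\S\S12.3, 12.4]{DI}). Since $f\theta$ is of integral weight and $\theta^{-1}$ has coefficients in $\mathbf{Z}$, the coefficients of $f$ generate a finitely generated $\mathbf{Z}$-module.

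We say that an eigenform $f$ is {\it normalized} if
\begin{enumerate}
\item[(a)] $f$ is integral, $\widetilde{f}\ne0$, and $a_{n}(f)=0$ for $n\notin\mathcal{C}(N)$,
\item[(b)] the order of $\chi$ is a power of $2$,
\item[(c)] $\omega(p_{0})$ is a unit of $\mathfrak{o}$ for some prime $p_{0}\nmid N$.
\end{enumerate}

\begin{lem}\label{lem:normalize}
Let $f$ be an eigenform satisfying (c), with $a_{n}(f)\ne0$ for some $n\in\mathcal{C}(N)$. Then there is a normalized eigenform, of level a power of $N$, whose coefficients vanish at the same $n\in\mathcal{C}(N)$ as those of $f$, and whose eigenvalues differ from those of $f$ by roots of unity.
\end{lem}
\begin{proof}
For a character $\psi$ modulo $N$, the twist $\sum\psi(n)a_{n}(f)\mathbf{e}(nz)$ lies in $\mathbf{S}_{k+1/2}(N^{3},\chi\psi^{2})$ (\cite[\S7]{SS}), and it is an eigenform with eigenvalues $\psi(p)^{2}\omega(p)$. A twist by a suitable $\psi$ of odd order gives (b). The mean of the twists by all $\psi$ with $\psi^{2}$ trivial retains exactly the coefficients with $n\in\mathcal{C}(N)$. Finally we divide by a coefficient of least valuation.
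\end{proof}

Until the end of Sect.~\ref{sect:comm}, $f$ is a normalized eigenform. Let $Q$ be square free and prime to $N$. For $m|Q$ put
\begin{align*}
f^{(m)}(z):=\sum_{(n,NQ)=1}a_{mn}(f)\mathbf{e}(nz),
\end{align*}
and let $V(Q)$ be the span of the $f^{(m)}$. By \cite[Proposition 1.5]{Shimura}, followed by the twist by the trivial character modulo $NQ$, we have $f^{(m)}\in\mathbf{S}_{k+1/2}(M,\chi\chi_{m})$ with $M=(NQ)^{3}$. The characters $\chi\chi_{m}$ are distinct. So for $x\in G$ there is an operator $[x]$ on $V(Q)$ with $[x]f^{(m)}=\chi_{m}(x)f^{(m)}$.

Let $\mathbf{T}=\mathbf{T}(Q)$ be the $\mathbf{Z}_{2}$-algebra generated by the $T_{p},\langle p\rangle$ $(p\nmid NQ)$ acting on the cusp forms of weight $k+1$ on $\Gamma_{1}(M)$. It is finitely generated as a $\mathbf{Z}_{2}$-module, and its elements are simultaneously diagonalizable. To each eigenspace Deligne \cite{Deligne} attaches a two dimensional $2$-adic representation of $G$ unramified outside $NQ$. Let $t(x)$ and $\delta(x)$ act on the eigenspace by the trace and the determinant of $x$. Then $t(\sigma_{p})=T_{p}$ and $\delta(\sigma_{p})=p^{k}\langle p\rangle$. By the Chebotarev density theorem, $t$ and $\delta$ are continuous maps of $G$ to $\mathbf{T}$. The map $\delta$ is multiplicative, and
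\begin{align}
t(1)=2,\qquad t(xy)=t(yx),\qquad t(x)t(y)=t(xy)+\delta(y)t(xy^{-1}).\label{eqn:trace}
\end{align}
The form $f^{(m)}\theta$ has weight $k+1$ and character $\chi\chi_{m}\chi_{-1}^{k+1}$. Hence
\begin{align}
\delta(\sigma_{p})(H\theta)=\chi(p)\chi_{-1}(p)^{k+1}p^{k}\,([\sigma_{p}]H)\theta\qquad(H\in V(Q)).\label{eqn:diamond}
\end{align}
In particular the operators $[x]$ preserve integrality. If $H$ is integral, then $H\theta\equiv H\pmod{2}$.

\begin{lem}\label{lem:square}
If $H\in V(Q)$ is integral and $p\nmid NQ$, then $T_{p}^{2}(H\theta)\equiv\omega(p)H\pmod{2}$.
\end{lem}
\begin{proof}
Put $g=H\theta$ and $\delta_{p}=\delta(\sigma_{p})$. From $a_{n}(T_{p}g)=a_{pn}(g)+a_{n/p}(\delta_{p}g)$ we obtain
\begin{align*}
a_{n}(T_{p}^{2}g)=a_{p^{2}n}(g)+\epsilon_{n}a_{n}(\delta_{p}g)+a_{n/p^{2}}(\delta_{p}^{2}g),
\end{align*}
where $\epsilon_{n}=2$ if $p|n$, and $\epsilon_{n}=1$ otherwise. By (\ref{eqn:diamond}) we have $\delta_{p}g\equiv\chi(p)[\sigma_{p}]H$ and $\delta_{p}^{2}g\equiv\chi(p)^{2}H$ modulo $2$. On the other hand, (\ref{eqn:hecke}) with $mn$ in place of $n$ gives
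\begin{align*}
\omega(p)a_{n}(H)=a_{p^{2}n}(H)+\chi(p)\Bigl(\tfrac{(-1)^{k}n}{p}\Bigr)p^{k-1}a_{n}([\sigma_{p}]H)+\chi(p)^{2}p^{2k-1}a_{n/p^{2}}(H).
\end{align*}
The two right hand sides are congruent modulo $2$.
\end{proof}

Let $W(Q)$ be the $\mathbf{F}$-span of the reductions of the forms $T(H\theta)$, where $T\in\mathbf{T}$ and where $H\in V(Q)$ is integral. Let $A=A(Q)$ be the $\mathbf{F}$-algebra of endomorphisms of $W(Q)$ generated by $\mathbf{T}$. It is commutative and of finite dimension. From now on $t,\delta$ denote the induced maps of $G$ to $A$, which are locally constant. For integral $H\in V(Q)$ we have
\begin{align}
\delta(x)\widetilde{H}=\widetilde{[x]H},\qquad a_{1}(t(\sigma_{p})\widetilde{H})=a_{p}(\widetilde{H})\quad(p\nmid NQ).\label{eqn:frob}
\end{align}
Here the first equality follows from (\ref{eqn:diamond}) and (b), and it shows that $\delta(x)^{2}=1$. We write $\widetilde{f}$ also for the reduction of $f^{(1)}\in V(Q)$. It is fixed by all the $\delta(x)$.

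\begin{lem}\label{lem:algebra}
(i) There is a locally constant function $\tau:G\to\mathbf{F}$, independent of $Q$, such that $\tau(\sigma_{p})$ is the reduction of $\omega(p)$ for $p\nmid N$, and $t(x^{2})=t(x)^{2}=\tau(x)$ for $x\in G$. The square of every element of $A$ is a scalar.

(ii) The function $x\mapsto t(x)\widetilde{f}$ factors through the Galois group of an extension unramified outside $N$. The dimension of $A\widetilde{f}$ is at most $D:=\dim W(1)$.

(iii) There is $x_{1}\in G(N)$ with $a_{1}(t(x_{1})\widetilde{f})\ne0$.
\end{lem}
\begin{proof}
(i) By Lemma \ref{lem:square}, $t(\sigma_{p})^{2}$ is the reduction of $\omega(p)$. The Frobenius elements are dense. So $t(x)^{2}$ is a scalar $\tau(x)$ when $Q=1$, and it is the same scalar for every $Q$. The equality $t(x^{2})=t(x)^{2}$ is a case of (\ref{eqn:trace}). The last assertion holds because $A$ has characteristic $2$ and is generated by the $t(x)$ and the $\delta(x)$.

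(ii) By (\ref{eqn:trace}) the span of the $t(x)\widetilde{f}$ is stable under $A$. It contains $\widetilde{f}$, since $t(\sigma_{p_{0}}^{2})=\tau(\sigma_{p_{0}})\ne0$. Hence it is $A\widetilde{f}$. Consider the deletion of the coefficients whose indices are not prime to $Q$. It sends $t(x)\widetilde{f}\in W(1)$ to $t(x)\widetilde{f}\in W(Q)$ for $x=\sigma_{p}$ $(p\nmid NQ)$, and hence for all $x$. This reduces (ii), and also (iii), to the case $Q=1$. In that case (ii) is clear.

(iii) Take $n$ with $a_{n}(\widetilde{f})\ne0$. Then $(n,N)=1$ and $a_{1}(T_{n}\widetilde{f})\ne0$. Since $T_{n}\widetilde{f}\in A\widetilde{f}$, we have $a_{1}(t(x_{1})\widetilde{f})\ne0$ for some $x_{1}$, which we may take to be a Frobenius element $\sigma_{p}$. Then $a_{p}(f)\ne0$, so that $p\in\mathcal{C}(N)$ and $x_{1}\in G(N)$.
\end{proof}

\section{Divided differences}\label{sect:diff}
We construct cubes of integers $m$ on which $a_{mn}(f)$, up to units, is a polynomial function modulo each power of $2$.

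Let $\Sigma$ be an infinite set of primes $q\nmid N$ for which $\omega(q)$ is a unit. Let $q_{1},q_{1}',q_{2},q_{2}',\dots$ be distinct elements of $\Sigma$, and put $m_{j}=q_{j}q_{j}'$, $Q_{j}=m_{1}\cdots m_{j}$ and $Q_{0}=1$. We call the sequence $(m_{j})$ {\it adapted} to $f$ if for every $j$
\begin{align*}
q_{j}\equiv q_{j}'\pmod{N},\qquad T_{q_{j}}\equiv T_{q_{j}'}\pmod{2\mathbf{T}(Q_{j-1})}.
\end{align*}
The rings $\mathbf{T}(Q)/2\mathbf{T}(Q)$ are finite. Hence adapted sequences exist by the pigeonhole principle, and one sequence can be adapted to finitely many forms at once. We fix an adapted sequence. Note that $m_{j}\in\mathcal{C}(N)$.

Let $\nu\ge0$ and $Q=Q_{\nu}$. For subsets $J,K$ of $\{1,\dots,\nu\}$ we put $m_{J}=\prod_{j\in J}m_{j}$, and we define elements of $V(Q)$ by
\begin{align*}
f^{J}:=\Bigl(\prod_{j\in J}\omega(q_{j})\Bigr)^{-1}f^{(m_{J})},\qquad E_{K}:=2^{-|K|}\sum_{J\subset K}(-1)^{|K-J|}f^{J}.
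\end{align*}
By inversion we have
\begin{align}
f^{J}=\sum_{K\subset J}2^{|K|}E_{K}.\label{eqn:taylor}
\end{align}

\begin{lem}\label{lem:integral}
Every $E_{K}$ is integral.
\end{lem}
\begin{proof}
We use induction on $\nu$, the case $\nu=0$ being clear. Let $H\in V(Q_{\nu-1})$ be integral, and let $n$ be prime to $NQ_{\nu}$. By Lemma \ref{lem:square},
\begin{align*}
a_{m_{\nu}n}(H)\equiv a_{n}(T_{q_{\nu}}T_{q_{\nu}'}(H\theta))\equiv a_{n}(T_{q_{\nu}}^{2}(H\theta))\equiv\omega(q_{\nu})a_{n}(H)\pmod{2}.
\end{align*}
If $\nu\in K$, then we take $H=E_{K-\{\nu\}}\in V(Q_{\nu-1})$ and note that $2a_{n}(E_{K})=\omega(q_{\nu})^{-1}a_{m_{\nu}n}(H)-a_{n}(H)$. If $\nu\notin K$, then the induction hypothesis applies directly.
\end{proof}

By a {\it cube of dimension $l$} we mean a system $(J_{0};J_{1},\dots,J_{l})$ of disjoint subsets of $\{1,\dots,\nu\}$ with $J_{1},\dots,J_{l}$ nonempty. Its vertices are the sets $J(I):=J_{0}\cup\bigcup_{i\in I}J_{i}$ for $I\subset\{1,\dots,l\}$, and its divided differences are
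\begin{align}
H_{I}:=2^{-|I|}\sum_{I'\subset I}(-1)^{|I-I'|}f^{J(I')}.\label{eqn:defH}
\end{align}

\begin{lem}\label{lem:eta}
(i) Every $H_{I}$ is integral, and $\widetilde{H}_{\emptyset}=\widetilde{f}$.

(ii) Let $1\le i\le l$. Suppose that $g\in G$ satisfies $\chi_{m_{j}}(g)=-1$ for exactly one $j\le\nu$, and that this $j$ lies in $J_{i}$. Then $(1+\delta(g))\widetilde{H}_{I}$ is $\widetilde{H}_{I-\{i\}}$ if $i\in I$, and it is $0$ if $i\notin I$.
\end{lem}
\begin{proof}
(i) By (\ref{eqn:taylor}), $H_{I}$ is the sum of $2^{|K|-|I|}E_{K}$ over those $K\subset J(I)$ which meet $J_{i}$ for every $i\in I$. They satisfy $|K|\ge|I|$, and $E_{\emptyset}=f^{(1)}$.

(ii) The operator $1+[g]$ kills $f^{J(I')}$ if $i\in I'$, and doubles it otherwise. Hence $(1+[g])H_{I}$ is $-H_{I-\{i\}}$ if $i\in I$, and it is $2H_{I}$ if $i\notin I$. Now use (\ref{eqn:frob}).
\end{proof}

Let $B$ be a finite abelian $2$-group and let $S$ be a finite set. A function $\phi$ of the subsets of $S$ with values in $B$ is a {\it polynomial of degree $\le v$} if $\phi(J)=\sum_{K\subset J,\,|K|\le v}c_{K}$ with $c_{K}\in B$. It is then determined by its values on the sets with at most $v$ elements. The next lemma is a consequence of the argument of Chevalley and Warning.

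\begin{lem}\label{lem:chevalley}
For given $B$ and $v\ge1$ there is an integer $C$ with the following property. If $|S|\ge Cl^{v+1}$ and $\phi$ is a polynomial of degree $\le v$, then there are disjoint nonempty sets $J_{1},\dots,J_{l}\subset S$ such that $\phi$ takes the value $\phi(\emptyset)$ on every union of them.
\end{lem}
\begin{proof}
We first show that there is $C_{0}=C_{0}(B,v)$ such that any $s$ polynomials $\phi_{1},\dots,\phi_{s}$ of degree $\le v$ on a set with more than $C_{0}s$ elements satisfy $\phi_{i}(J)=\phi_{i}(\emptyset)$ $(1\le i\le s)$ for some $J\ne\emptyset$. Taking coordinates, we may assume that $B=\mathbf{Z}/2^{w}$ and $\phi_{i}(\emptyset)=0$. Lift $\phi_{i}$ to a polynomial $P_{i}$ over $\mathbf{Z}$ of degree $\le v$ in variables with values $0,1$. The integer $\prod_{i}\binom{P_{i}-1}{2^{w}-1}$ is odd if and only if $2^{w}$ divides every $P_{i}$. As a polynomial it has degree at most $2^{w}vs$. If there are more variables than this, then its alternating sum over all points is $0$. The number of common zeros of the $\phi_{i}$ is then even, and $\emptyset$ is one of them. This proves the claim.

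Suppose that $J_{1},\dots,J_{j-1}$ are chosen, with $j\le l$. We apply the claim to the functions $J\mapsto\phi(K\cup J)$, where $K$ runs over the unions of at most $v$ of the chosen sets. There are at most $l^{v}$ such functions, so $C_{0}l^{v}+1$ unused elements of $S$ suffice to produce $J_{j}$. At the end, $I\mapsto\phi(\bigcup_{i\in I}J_{i})$ is a polynomial of degree $\le v$. Removing the largest element of $I$ repeatedly, we see that its value is $\phi(\emptyset)$ for $|I|\le v$. Hence it is constant.
\end{proof}

\section{Commutators}\label{sect:comm}
Our aim here is to show that the $p$-th coefficients of the divided differences of a large cube are very rarely all divisible by the maximal ideal of $\mathfrak{o}$ (Proposition \ref{prop:rare}). We fix $\nu$, $Q=Q_{\nu}$ and a cube of dimension $l$.

Take a finite quotient $G_{0}$ of $G$ through which $t$ and $\delta$ factor, and extend $t$ linearly to the group ring $A[G_{0}]$. Let $R$ be the quotient of $A[G_{0}]$ by the two-sided ideal $\{z\mid t(zz')=0\mbox{ for all }z'\}$. Then $t$ is an $A$-linear function on $R$. By (\ref{eqn:trace}), the anti-automorphism of $A[G_{0}]$ given by $y^{\ast}=\delta(y)y^{-1}$ for $y\in G_{0}$ descends to $R$, and
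\begin{align}
z+z^{\ast}=t(z)\quad(z\in R),\qquad y^{2}=t(y)y+\delta(y)\quad(y\in G_{0}).\label{eqn:CH}
\end{align}
Let $L$ be the field generated by $\sqrt{-1}$ and the square roots of the prime divisors of $NQ$. Let $\Gamma$ be the image of $G$ in $R^{\times}\times\mathrm{Gal}(L/\mathbf{Q})$. It is the Galois group of a finite extension unramified outside $NQ$, and $t,\delta,\tau$ are functions on it. When an element of $\Gamma$ occurs in a formula in $R$, its first component is meant. Let $\Gamma(N)$ be the image of $G(N)$ in $\Gamma$, and let $P$ be the normal subgroup of $\Gamma$ generated by the inertia groups at the primes dividing $Q$.

By Lemma \ref{lem:algebra} (ii), $t(x)\widetilde{f}$ depends only on $x$ modulo $P$. So for $x\in P$ we have $t(x)\widetilde{f}=t(1)\widetilde{f}=0$. Since $\widetilde{f}\ne0$ by Lemma \ref{lem:algebra} (iii), this gives $t(x^{2})=\tau(x)=0$. Applying (\ref{eqn:CH}) to $x^{2}$, we obtain
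\begin{align}
x^{4}=1\qquad(x\in P).\label{eqn:exp4}
\end{align}
Thus $P$ is a $2$-group.

Let $h\in\Gamma$ be the image of $\sigma_{p_{0}}^{2^{w}}$, where $w\ge1$ is so large that $h$ has odd order. Then $\delta(h)=1$, and $t(h)$ is a nonzero scalar by Lemma \ref{lem:algebra} (i). Write $t(h)=\zeta+\zeta^{-1}$ with $\zeta\in\mathbf{F}^{\times}$, so that $\zeta^{2}\ne\zeta^{-2}$. By (\ref{eqn:CH}),
\begin{align*}
e:=(h+\zeta^{-1})/t(h),\qquad e':=1+e
\end{align*}
are orthogonal idempotents of $R$, with $h=\zeta e+\zeta^{-1}e'$, $t(e)=t(e')=1$ and $e^{\ast}=e'$. If $z\in eRe$, then $z^{\ast}\in e'Re'$, and hence $z=t(z)e$ by (\ref{eqn:CH}). Likewise $z=t(z)e'$ for $z\in e'Re'$. So each $z\in R$ is written uniquely as
\begin{align*}
z=ae+b+c+de'\qquad(a,d\in A,\ b\in eRe',\ c\in e'Re).
\end{align*}
We put $z^{\circ}:=b+c$. We have $t(b)=t(c)=0$, $bc=t(bc)e$, $cb=t(bc)e'$ and $z^{\ast}=de+b+c+ae'$. For $y=ae+b+c+de'$ in $\Gamma$ it follows that
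\begin{align}
y^{-1}=\delta(y)(de+b+c+ae'),\qquad ad+t(bc)=\delta(y).\label{eqn:inverse}
\end{align}
For such $y$ we put $\beta(y):=ab\in eRe'$, $\gamma(y):=dc\in e'Re$ and
\begin{align*}
Y(y):=(y^{\circ}y^{-1})^{\circ}=\delta(y)(\beta(y)+\gamma(y)).
\end{align*}

\begin{lem}\label{lem:comm}
There are $\eta_{1},\dots,\eta_{l}\in A$ with the following properties, where $\eta_{I}:=\prod_{i\in I}\eta_{i}$.

(i) $\eta_{I'}\widetilde{H}_{I}$ is $\widetilde{H}_{I-I'}$ if $I'\subset I$, and it is $0$ otherwise.

(ii) If $|I|\ge2$ and $y\in\Gamma$, then $1+\eta_{I}Y(y)$ is a commutator in $\Gamma$.
\end{lem}
\begin{proof}
Let $1\le i\le l$ and choose $j\in J_{i}$. An inertia group at $q_{j}$ contains an element on which $\chi_{m_{j}}$ is $-1$ and the other $\chi_{m_{j'}}$ are $1$. The group generated by $h$ has odd order. It acts on the $2$-group $P$ by conjugation, and it acts trivially on the image of $P$ in $\mathrm{Gal}(L/\mathbf{Q})$. Under a coprime action the fixed points of a quotient lift to fixed points (\cite[8.2.2]{KS}). Hence there is $g_{i}\in P$ which commutes with $h$ and satisfies the assumption of Lemma \ref{lem:eta} (ii). Put $\eta_{i}:=1+\delta(g_{i})$. Then (i) holds, and $\eta_{i}^{2}=0$.

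Since $g_{i}$ commutes with $e$, we have $g_{i}=ae+de'$ with $ad=\delta(g_{i})$. By (\ref{eqn:exp4}), $a^{4}=d^{4}=1$. As $a^{2},d^{2}$ are scalars, $a^{2}=d^{2}=1$. So $a/d=d/a=1+\eta_{i}$, that is,
\begin{align*}
g_{i}zg_{i}^{-1}=z+\eta_{i}z^{\circ}\qquad(z\in R).
\end{align*}
Therefore $g_{i}yg_{i}^{-1}y^{-1}=1+\eta_{i}y^{\circ}y^{-1}$. If $u=1+\eta_{I'}z\in\Gamma$ with $I'\ne\emptyset$, then $\eta_{I'}^{2}=0$, and
\begin{align*}
g_{i}ug_{i}^{-1}u^{-1}=(1+\eta_{I'}z+\eta_{i}\eta_{I'}z^{\circ})(1+\eta_{I'}z)=1+\eta_{i}\eta_{I'}z^{\circ}.
\end{align*}
Taking the commutators with the $g_{i}$ $(i\in I)$ one after another, we obtain (ii).
\end{proof}

The next lemma says that the elements $Y(y)$ are numerous enough.

\begin{lem}\label{lem:generate}
Let $x\in\Gamma(N)$ satisfy $\tau(x)\ne0$. Then there are $\rho$ with $0\le\rho\le2D$ and $y_{1},\dots,y_{\rho}\in\Gamma$ such that
\begin{align}
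a_{1}\bigl(t(xY(y_{1})\cdots Y(y_{\rho}))\widetilde{f}\,\bigr)\ne0.\label{eqn:tuple}
\end{align}
\end{lem}
\begin{proof}
Let $A'$ be the $\mathbf{F}$-subalgebra of $A$ generated by the $\delta(y)$ and by the elements
\begin{align*}
t(Y(y)Y(y'))=\delta(yy')\{t(\beta(y)\gamma(y'))+t(\gamma(y)\beta(y'))\}\qquad(y,y'\in\Gamma).
\end{align*}
We have $\beta(hy)=\zeta^{2}\beta(y)$ and $\gamma(hy)=\zeta^{-2}\gamma(y)$. Comparing the above element with the one for $(hy,y')$, we see that $t(\beta(y)\gamma(y'))\in A'$. Hence
\begin{align*}
R':=A'e+A'e'+\sum_{y}A'\beta(y)+\sum_{y}A'\gamma(y)
\end{align*}
is a subring of $R$, and $t(R')\subset A'$. Let $y=ae+b+c+de'$ be in $\Gamma$. By (\ref{eqn:inverse}),
\begin{align*}
t(\beta(y)\gamma(y))=ad\cdot t(bc)=(ad)^{2}+\delta(y)ad.
\end{align*}
Since $(ad)^{2}$ is a scalar, $ad\in A'$. By (\ref{eqn:CH}) and (\ref{eqn:inverse}),
\begin{align*}
y^{2}=\delta(y)+(a^{2}+ad)e+(d^{2}+ad)e'+\beta(y)+\beta(y^{-1})+\gamma(y)+\gamma(y^{-1}).
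\end{align*}
Thus $R'$ contains all the squares of elements of $\Gamma$, and so all their products.

The group $\Gamma/P$ belongs to an extension unramified outside $N$, so its quadratic characters are trivial on $\Gamma(N)$. Therefore every element of $\Gamma(N)$ is a product of squares modulo $P$. Let $x_{1}$ be as in Lemma \ref{lem:algebra} (iii). It follows that $t(x)\widetilde{f}=\alpha\widetilde{f}$ and $t(x_{1})\widetilde{f}=\alpha_{1}\widetilde{f}$ with $\alpha,\alpha_{1}\in A'$. Then
\begin{align}
a_{1}(t(x)\alpha\alpha_{1}\widetilde{f})=\tau(x)\,a_{1}(t(x_{1})\widetilde{f})\ne0.\label{eqn:nonzero}
\end{align}
The space $A'\widetilde{f}$ has dimension at most $D$, and the $\delta(y)$ act trivially on it. Hence it is spanned by the images of $\widetilde{f}$ under the products of at most $D$ elements $t(Y(y)Y(y'))$. So (\ref{eqn:nonzero}) remains nonzero with one such product in place of $\alpha\alpha_{1}$. Finally $Y(y)^{\ast}=Y(y)$, and so
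\begin{align*}
t(Y(y)Y(y'))=Y(y)Y(y')+Y(y')Y(y)
\end{align*}
in $R$ by (\ref{eqn:CH}). Since $t$ is $A$-linear, we may move the product inside $t(x)$ and expand it. One of the resulting terms satisfies (\ref{eqn:tuple}).
\end{proof}

\begin{prop}\label{prop:rare}
Let $\kappa\ge2$. There are $c_{0}>0$ and $l_{0}$, depending only on $D$ and $\kappa$, such that for every $\nu$ and every cube of dimension $l\ge l_{0}$, the set
\begin{align*}
Z:=\{x\in G(N)\mid\tau(x)\ne0,\ a_{1}(t(x)\widetilde{H}_{I})=0\mbox{ for all $I$ with }|I|\le2D\kappa\}
\end{align*}
has measure at most $\exp(-c_{0}l^{\kappa})$.
\end{prop}
\begin{proof}
The set $Z$ is the inverse image of a subset of $\Gamma$, which we denote by the same letter. Let $U$ be the subgroup of $\Gamma$ generated by the commutators $1+\eta_{I}Y(y)$ $(|I|\ge2)$ of Lemma \ref{lem:comm}. It lies in $\Gamma(N)$. Since the $\eta_{i}$ kill $\widetilde{f}=\widetilde{H}_{\emptyset}$, neither $\tau(x)$ nor the left hand side of (\ref{eqn:tuple}) changes when $x$ is multiplied on the right by an element of $U$. So it is enough to bound the proportion of elements of $Z$ in each coset $xU$ with $x\in\Gamma(N)$, $\tau(x)\ne0$. By Lemma \ref{lem:generate} we may fix $y_{1},\dots,y_{\rho}$ so that (\ref{eqn:tuple}) holds on the whole coset. If $\rho=0$, then the coset does not meet $Z$, as we see by taking $I=\emptyset$. Let $\rho\ge1$.

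Let $\mathcal{I}$ be a maximal family of subsets of $\{1,\dots,l\}$ with $\rho\kappa$ elements, any two of which have fewer than $\kappa$ elements in common. By the maximality, for large $l$ we have
\begin{align*}
|\mathcal{I}|\ge\binom{l}{\rho\kappa}\Big/\binom{\rho\kappa}{\kappa}\binom{l}{\rho\kappa-\kappa}\ge c_{1}l^{\kappa}
\end{align*}
with $c_{1}=c_{1}(D,\kappa)>0$. Divide each $I\in\mathcal{I}$ into sets $I_{1},\dots,I_{\rho}$ with $\kappa$ elements each. For $\epsilon=(\epsilon_{1},\dots,\epsilon_{\rho})\in\{0,1\}^{\rho}$ put
\begin{align*}
u_{I}(\epsilon):=(1+\epsilon_{1}\eta_{I_{1}}Y(y_{1}))\cdots(1+\epsilon_{\rho}\eta_{I_{\rho}}Y(y_{\rho}))\in U.
\end{align*}
Let $x$ be any element of the coset. Choose $\epsilon^{I}\in\{0,1\}^{\rho}$ $(I\in\mathcal{I})$ independently and uniformly at random, and put $x':=x\prod_{I\in\mathcal{I}}u_{I}(\epsilon^{I})$, the product being taken in a fixed order.

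If $I,I'$ are distinct members of $\mathcal{I}$, then no $I'_{s}$ is contained in $I$, and so $\eta_{I'_{s}}\widetilde{H}_{I}=0$. Hence
\begin{align*}
a_{1}(t(x')\widetilde{H}_{I})=a_{1}\bigl(t(xu_{I}(\epsilon^{I}))\widetilde{H}_{I}\bigr),
\end{align*}
which depends only on $\epsilon^{I}$. The sum of the right hand side over all values of $\epsilon^{I}$ is
\begin{align*}
a_{1}\bigl(t(xY(y_{1})\cdots Y(y_{\rho}))\,\eta_{I}\widetilde{H}_{I}\bigr).
\end{align*}
This is not $0$, by (\ref{eqn:tuple}) and $\eta_{I}\widetilde{H}_{I}=\widetilde{f}$. Thus the events $a_{1}(t(x')\widetilde{H}_{I})=0$ $(I\in\mathcal{I})$ are independent, and each has probability at most $1-2^{-\rho}$. So the probability that $x'\in Z$ is at most $(1-2^{-2D})^{c_{1}l^{\kappa}}$. If $x$ is uniformly distributed on the coset, then so is $x'$. This proves the proposition.
\end{proof}

\section{Common nonzero Fourier coefficients}\label{sect:common}
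We now prove the main theorem. In it each form is allowed its own identification of $\mathbf{C}$ with $\overline{\mathbf{Q}}_{2}$.

\begin{thm}\label{thm:common}
Let $f_{i}\in\mathbf{S}_{k_{i}+1/2}(N,\psi_{i})$ $(1\le i\le r,\ k_{i}\ge1)$ be eigenforms with eigenvalues $\omega_{i}(p)$, each of which has a nonzero coefficient at some $n\in\mathcal{C}(N)$. Let $\mathcal{P}$ be the set of primes $p\nmid N$ for which all the $\omega_{i}(p)$ are $2$-adic units, and assume that $\mathcal{P}$ is not empty.

(i) The set $\mathcal{P}\cap\mathcal{C}(N)$ has positive density among the primes.

(ii) Let $\Sigma$ be any infinite subset of $\mathcal{P}$, and let $\varepsilon>0$. Then there is a finite set $\mathcal{M}\subset\mathcal{C}(N)$ of square free products of primes of $\Sigma$ with the following property. For every $p\in\mathcal{P}\cap\mathcal{C}(N)$ outside a set of primes of density $\le\varepsilon$, there is $m\in\mathcal{M}$ with $p\nmid m$ and
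\begin{align*}
a_{mp}(f_{1})\,a_{mp}(f_{2})\cdots a_{mp}(f_{r})\ne0.
\end{align*}
\end{thm}
\begin{proof}
The sets $\mathcal{C}(N)$ and $\mathcal{P}$ do not change when $N$ is replaced by a power of it. So by Lemma \ref{lem:normalize} we may assume that the $f_{i}$ are normalized. Let $\tau_{i},D_{i}$ be attached to $f_{i}$ by Lemma \ref{lem:algebra}.

(i) A prime $p\nmid N$ lies in $\mathcal{P}\cap\mathcal{C}(N)$ if and only if $\sigma_{p}$ lies in the set of $x\in G(N)$ with $\tau_{1}(x)\cdots\tau_{r}(x)\ne0$. This set is open and closed, and it contains $\sigma_{p_{0}}^{2}$ for $p_{0}\in\mathcal{P}$. The assertion follows from the Chebotarev density theorem.

(ii) Choose a sequence $(m_{j})$ made from $\Sigma$ and adapted to all the $f_{i}$. We prove the following statement by induction on $s=0,1,\dots,r$. Its case $s=r$ gives (ii), with $\mathcal{M}$ the set of the $m_{J}$.

\smallskip\noindent
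$(\ast_{s})$ {\it There are $\nu\ge0$ and $v\ge1$ such that every $p\in\mathcal{P}\cap\mathcal{C}(N)$ outside a set of density $\le s\varepsilon/r$ is prime to $Q_{\nu}$ and satisfies
\begin{align*}
a_{p}(f_{i}^{J})\not\equiv0\pmod{2^{v}}\qquad(1\le i\le s)
\end{align*}
for some $J\subset\{1,\dots,\nu\}$.}
\smallskip

For $s=0$ there is nothing to prove. Suppose that $(\ast_{s-1})$ holds with $\nu_{0}$ and $v$. The coefficients of $f_{i}$ and the values of $\psi_{i}$ lie in a finite extension of $\mathbf{Q}_{2}$, and so do the $\omega_{i}(p)$ by (\ref{eqn:hecke}). Let $\mathfrak{o}_{i}$ be its ring of integers. Put $B:=\prod_{i<s}\mathfrak{o}_{i}/2^{v}\mathfrak{o}_{i}$, and let $C$ be the integer of Lemma \ref{lem:chevalley}. Let $l$ be large, and put
\begin{align*}
\nu:=\nu_{0}+Cl^{v+1},\qquad S:=\{\nu_{0}+1,\dots,\nu\},\qquad\kappa:=v(v+1)+1.
\end{align*}

Consider all the pairs $(J_{0},\phi)$, where $J_{0}\subset\{1,\dots,\nu_{0}\}$ and where $\phi$ is a polynomial of degree $\le v$ on the subsets of $S$ with values in $B$. Their number is at most
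\begin{align*}
2^{\nu_{0}}|B|^{(|S|+1)^{v}}\le\exp(C'l^{\kappa-1})
\end{align*}
with $C'$ independent of $l$. For each pair we fix sets $J_{1},\dots,J_{l}\subset S$ as in Lemma \ref{lem:chevalley}. Let $Z(J_{0},\phi)$ be the set which Proposition \ref{prop:rare} attaches to the form $f_{s}$ and the cube $(J_{0};J_{1},\dots,J_{l})$. The union $Z$ of these sets is open, closed and invariant under conjugation. Its measure is at most $\exp(C'l^{\kappa-1}-c_{0}l^{\kappa})$, and we fix $l$ so large that this is $\le\varepsilon/r$. To the exceptional primes of $(\ast_{s-1})$ we add those with $\sigma_{p}\in Z$ and those dividing $Q_{\nu}$. The resulting set has density $\le s\varepsilon/r$.

Let $p\in\mathcal{P}\cap\mathcal{C}(N)$ be any other prime, and let $J_{0}$ be the set which $(\ast_{s-1})$ gives for it. By (\ref{eqn:taylor}) and Lemma \ref{lem:integral},
\begin{align*}
\phi(J):=\bigl(a_{p}(f_{i}^{J_{0}\cup J})\bmod2^{v}\bigr)_{i<s}\qquad(J\subset S)
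\end{align*}
is a polynomial of degree $\le v$. At every vertex $J$ of the cube fixed for $(J_{0},\phi)$ we therefore have
\begin{align*}
a_{p}(f_{i}^{J})\equiv a_{p}(f_{i}^{J_{0}})\not\equiv0\pmod{2^{v}}\qquad(i<s).
\end{align*}
Let $H_{I}$ be the divided differences of $f_{s}$ on this cube. Since $\sigma_{p}\notin Z(J_{0},\phi)$, it follows from (\ref{eqn:frob}) that $a_{p}(H_{I})$ is a unit for some $I$ with $|I|\le2D_{s}\kappa$. By (\ref{eqn:defH}) there is then a vertex $J$ with $a_{p}(f_{s}^{J})\not\equiv0$ modulo $2^{2D_{s}\kappa+1}$. This proves $(\ast_{s})$, with $2D_{s}\kappa+1>v$ in place of $v$.
\end{proof}

\begin{cor}\label{cor:series}
Under the assumptions of the theorem, $a_{n}(f_{1})\cdots a_{n}(f_{r})\ne0$ for $\gg X/\log X$ square free integers $n\le X$ in $\mathcal{C}(N)$. In particular none of the series $L(s;f_{i},f_{j})$ is identically zero.
\end{cor}
\begin{proof}
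Take $\Sigma=\mathcal{P}$, and take $\varepsilon$ smaller than the density of $\mathcal{P}\cap\mathcal{C}(N)$.
\end{proof}

\section{Applications --- Central values}\label{sect:central}
To pass from Fourier coefficients to central values we need the following known result.

\begin{prop}[Waldspurger, Friedberg and Hoffstein]\label{prop:wald}
Let $F$ be a newform of weight $2k$ with trivial character and with root number $+1$. Let $N$ be divisible by $8$ and by the level of $F$. Then there is an eigenform $f$ of weight $k+1/2$, of level a power of $N$, such that

(i) for $p\nmid N$, $\omega(p)$ is the product of $a_{p}(F)$ and a root of unity,

(ii) for square free $n\in\mathcal{C}(N)$, $a_{n}(f)\ne0$ if and only if $L(k,F\otimes\chi_{n})\ne0$,

(iii) there is a square free $n\in\mathcal{C}(N)$ with $a_{n}(f)\ne0$.
\end{prop}

We indicate how this is read off from \cite{W1,W2}, whose results are stated in adelic form in Baruch and Mao \cite[\S\S3, 4]{BM}. Let $\pi$ be the automorphic representation of $F$, and let $\psi$ be the additive character of the adeles which is trivial on $\mathbf{Q}$ and is $\mathbf{e}(x)$ at infinity. By \cite[Theorem B]{FH} there is a square free $n\in\mathcal{C}(N)$ with $L(k,F\otimes\chi_{n})\ne0$. Since $n$ is a square at infinity and at the primes dividing $N$, it follows that the product $\pi'$ of the local theta lifts $\Theta(\pi_{v},\psi_{v})$ is a cuspidal automorphic representation of the metaplectic group. Take in $\pi'$ the vector which is of lowest weight at infinity and spherical at the primes not dividing $N$. At each $p|N$ let it be fixed by the upper unipotent matrices over $\mathbf{Z}_{p}$, an eigenvector of the diagonal matrices over $\mathbf{Z}_{p}$, and not killed by the $\psi_{p}$-Whittaker functional. This vector is an eigenform $f$ with (i). For $n\in\mathcal{C}(N)$ and $p|N$, the Whittaker functional of $\psi_{p}(nx)$ is the translate of that of $\psi_{p}$ by such a diagonal matrix, and so it does not kill the local vector. Waldspurger's formula then gives (ii), and (iii) follows.

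Let $F_{i}$ and $\mathfrak{l}_{i}$ $(1\le i\le r)$ be as in the introduction, and let $N$ be divisible by $8$ and by their levels. Let $\mathcal{P}$ be the set of primes $p\nmid N$ with $a_{p}(F_{i})\notin\mathfrak{l}_{i}$ for all $i$. Denote by $\overline{\rho}_{i}:G\to\mathrm{SL}_{2}(\mathbf{F})$ the semisimple representation attached to $F_{i}$ modulo $\mathfrak{l}_{i}$. By the Chebotarev density theorem, (\ref{cond:odd}) holds if and only if some element of $G$ has nonzero trace in every $\overline{\rho}_{i}$. In that case $\mathcal{P}$ is infinite for every choice of $N$.

\begin{thm}\label{thm:twists}
Suppose that $F_{1},\dots,F_{r}$ satisfy (\ref{cond:odd}) and have root number $+1$. Then $\mathcal{P}\cap\mathcal{C}(N)$ has positive density. For every infinite subset $\Sigma$ of $\mathcal{P}$ and every $\varepsilon>0$, there is a finite set $\mathcal{M}\subset\mathcal{C}(N)$ of square free products of primes of $\Sigma$ with the following property. For every $p\in\mathcal{P}\cap\mathcal{C}(N)$ outside a set of primes of density $\le\varepsilon$, there is $m\in\mathcal{M}$ with $p\nmid m$ and
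\begin{align*}
L(k_{1},F_{1}\otimes\chi_{mp})\cdots L(k_{r},F_{r}\otimes\chi_{mp})\ne0.
\end{align*}
In particular, every subset of $\mathcal{P}\cap\mathcal{C}(N)$ of positive upper density contains distinct primes whose product $d$ satisfies (\ref{eqn:goal}).
\end{thm}
\begin{proof}
Let $f_{i}$ be attached to $F_{i}$ by Proposition \ref{prop:wald}. For $f_{i}$ choose an identification of $\mathbf{C}$ with $\overline{\mathbf{Q}}_{2}$ which induces $\mathfrak{l}_{i}$, and apply Theorem \ref{thm:common}. For the last assertion we take the given subset as $\Sigma$, and we take $\varepsilon$ smaller than its upper density.
\end{proof}

\begin{cor}\label{cor:main}
Suppose that $F_{1},\dots,F_{r}$ satisfy (\ref{cond:odd}). Let $d_{0}$ be a square free integer such that all the $F_{i}\otimes\chi_{d_{0}}$ have root number $+1$, and let $\mathcal{S}$ be a finite set of places of $\mathbf{Q}$. Then there are $\gg X/\log X$ square free integers $d$ with $|d|\le X$ for which (\ref{eqn:goal}) holds and $d/d_{0}$ is a square at every place in $\mathcal{S}$.
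\end{cor}
\begin{proof}
A quadratic twist does not change $\overline{\rho}_{i}$. So the theorem applies to the newforms $F_{i}\otimes\chi_{d_{0}}$. We take $N$ divisible by $d_{0}$ and by the primes in $\mathcal{S}$, we take $\varepsilon$ small, and we put $d=d_{0}mp$.
\end{proof}

The condition (\ref{cond:odd}) is often a consequence of the same condition for the individual forms. Let $K_{i}$ be the fixed field of the kernel of $\overline{\rho}_{i}$.

\begin{lem}\label{lem:odd}
Suppose that no $\overline{\rho}_{i}$ is trivial, and that at most three distinct solvable extensions of $\mathbf{Q}$ occur among the $K_{i}$. Then (\ref{cond:odd}) holds.
\end{lem}
\begin{proof}
By Dickson's classification, $\mathrm{Gal}(K_{i}/\mathbf{Q})$ is cyclic of odd order, dihedral of twice odd order, or a simple group $\mathrm{SL}_{2}(\mathbf{F}_{2^{n}})$ with $n\ge2$. In each case it has elements of odd order $>1$, and they have nonzero trace. Let $G'$ be the subgroup of $G$ which is mapped into the maximal subgroup of odd order of every solvable $\mathrm{Gal}(K_{i}/\mathbf{Q})$. Its index is a power of $2$, so it is mapped onto each of these subgroups. The kernels are at most three subgroups of $G'$ of index $\ge3$, and they do not cover $G'$. Hence some element has nonzero trace in every solvable $\overline{\rho}_{i}$. A field $K_{i}$ with nonabelian simple group is linearly disjoint from the composite of the fields $K_{j}\ne K_{i}$. So the images of the element in the nonsolvable groups can be prescribed freely.
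\end{proof}

Thus Corollary \ref{cor:main} applies to any three newforms each of which has an odd coefficient in the sense of (\ref{cond:odd}). It applies also to any finite set of quadratic twists of one such form, which gives the following.

\begin{cor}\label{cor:basechange}
Let $F$ be a newform of weight $2k$ with trivial character which satisfies (\ref{cond:odd}), and let $K$ be a composite of finitely many quadratic fields. Suppose that for some $d_{0}$ the root number of $F\otimes\psi\chi_{d_{0}}$ is $+1$ for every character $\psi$ of $\mathrm{Gal}(K/\mathbf{Q})$. Then the $L$-function of $F\otimes\chi_{d}$ over $K$ is nonzero at $s=k$ for $\gg X/\log X$ square free integers $d$ with $|d|\le X$.
\end{cor}

\begin{remark}\label{rem:limit}
The condition (\ref{cond:odd}) is used twice in an essential way. It keeps the valuations of the forms $f^{(m_{J})}$ bounded on the cubes of Sect.~\ref{sect:diff}, and it provides the idempotent $e$ of Sect.~\ref{sect:comm}. It fails when some $\overline{\rho}_{i}$ is trivial, as for the forms of level one, and it can fail for four or more forms with distinct solvable $K_{i}$. We expect Corollary \ref{cor:main} to hold in these cases too, but we have no proof.
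\end{remark}

\section{Applications --- Rational points}\label{sect:points}
For a newform $F$ of weight $2$ with trivial character, let $\mathcal{A}_{F}$ be the associated abelian variety over $\mathbf{Q}$. No restriction is placed on its dimension below.

\begin{cor}
Let $F_{1},\dots,F_{r}$ be of weight $2$ and satisfy the assumptions of Corollary \ref{cor:main}. Let $\mathcal{A}$ be an abelian variety over $\mathbf{Q}$ isogenous to $\mathcal{A}_{F_{1}}\times\cdots\times\mathcal{A}_{F_{r}}$. Then for $\gg X/\log X$ square free integers $d$ with $|d|\le X$, the quadratic twist of $\mathcal{A}$ by $d$ has only finitely many rational points, and so $\mathcal{A}(\mathbf{Q}(\sqrt{d}))$ has the same rank as $\mathcal{A}(\mathbf{Q})$.
\end{cor}
\begin{proof}
Let $d$ satisfy (\ref{eqn:goal}). The twist of $\mathcal{A}_{F_{i}}$ by $d$ is isogenous to the abelian variety of the newform $F_{i}\otimes\chi_{d}$. By Shimura \cite{Shimura2}, all the conjugates of this newform have nonzero central value. The finiteness then follows from the theorem of Kolyvagin and Logachev \cite{KL}.
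\end{proof}

\end{document}
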